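\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,times}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jn}{\langle\nabla\rangle}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title[Small data blow-up for Schr\"odinger flow]
{Small data blow-up for Schr\"odinger flow into Hermitian manifolds}
\author{Claude}
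\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; Secondary 35B44, 53C55, 58J90}
\keywords{Schr\"odinger map, Hermitian manifold, blow-up, energy cascade}
\begin{abstract}
We construct Schr\"odinger maps from the flat two-torus to compact Hermitian
manifolds which start arbitrarily close to a constant map in $C^\infty$ and
become singular in finite time. No bubble forms. The gradient stays uniformly
small, and the solution stays bounded in $C^{1,\sigma}$ for every $\sigma<1$,
while its $H^2$-norm diverges. Such a singularity is impossible for K\"ahler
targets. It occurs for suitable Hermitian metrics on every compact complex
manifold of dimension at least two, and for arbitrarily small real-analytic
perturbations of the standard metric of $S^2\times S^2$. The proof uses an
infinite sequence of resonant instabilities, each of which squares the
frequency.
\end{abstract}
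\maketitle

\section{Introduction}
\label{section:introduction}
Let $(M,g)$ be a closed Riemannian manifold, and let $(N,J,h)$ be a compact
almost Hermitian manifold. The Schr\"odinger flow is the initial value problem
\begin{equation}
\frac{\p u}{\p t}=J_u\tau(u),\qquad u(0,\cdot)=u_0,
\label{equation:pde}
\end{equation}
for maps $u(t):M\to N$, where $\tau(u)$ is the tension field. It conserves the
Dirichlet energy, which is scale invariant when $M$ is a surface.

For K\"ahler targets, short-time existence goes back to Koiso \cite{koiso},
Ding and Wang \cite{DW} and McGahagan \cite{mcgahagan}. See Tu and Zhou
\cite{TZ} for rough data on tori. Chihara \cite{chihara} removed the K\"ahler
condition. He showed that the first order term coming from $\nabla^NJ$ can be
eliminated by a pseudodifferential transformation. When $M$ is a surface, his
theorem says that every $u_0\in H^{2s}$, $s=4,5,\dotsc$, has a unique solution
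in $C([-T,T];H^{2s})$, where $T>0$ depends only on $\lVert u_0\rVert_{H^8}$.
Thus smooth solutions exist for a short time whether or not $N$ is K\"ahler.

The next question is whether they stay smooth, and if not, how they break down.
See Ding \cite{ding}. For K\"ahler targets a good deal is known. The flow of
closed curves is global, by Wang and Zhou \cite{WZ}. On $\mathbb{R}^2$, small
energy implies global regularity. This is due to Bejenaru, Ionescu, Kenig and
Tataru \cite{BIKT} for $N=S^2$, and to Li \cite{li} for compact K\"ahler
manifolds. The singular solutions of Merle, Rapha\"el and Rodnianski \cite{MRR},
Perelman \cite{perelman} and Jendrej, Xu, Yuan and Zhao \cite{JXYZ} concentrate
a harmonic sphere. They need a definite amount of energy, and their gradient is
unbounded. In fact, for a flat source and a K\"ahler target, the classical
energy method controls all Sobolev norms as long as the gradient is bounded.

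On a closed manifold waves do not escape, and even small solutions may move
energy to high frequencies. For the cubic Schr\"odinger equation on
$\TT=(\mathbb{R}/2\pi\mathbb{Z})^2$, Colliander, Keel, Staffilani, Takaoka and
Tao \cite{CKSTT} obtained arbitrarily large growth of Sobolev norms from small
data, and Chen \cite{chen} obtained unbounded growth. Those solutions are
smooth for all time.

In this paper we show that, without the K\"ahler condition, a cascade of this
kind can reach infinite frequency in finite time. Consider a real-analytic
Hermitian metric on a ball about the origin of $\mathbb{C}^2$ which is invariant
under $(z_1,z_2)\mapsto(e^{i\vartheta_1}z_1,e^{i\vartheta_2}z_2)$ and has the
form
\begin{equation}
\begin{split}
&(1+\kappa_1|z_1|^2+\alpha|z_2|^2)|dz_1|^2+(1+\kappa_2|z_2|^2)|dz_2|^2\\
&\qquad+2b\im(\bar z_1z_2\,dz_1\,d\bar z_2)+O(|z|^4),
\qquad \alpha\ne0,\quad b>0.
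\end{split}
\label{equation:metric}
\end{equation}
The constants are real, and $\alpha$ and $b$ may be as small as we like.
Our main result is the following.

\begin{theorem}
\label{theorem:main}
Suppose that $(N,J,h)$ contains such a ball as a totally geodesic complex
submanifold, with center $p$. Let $M=\TT$. For every $s\in\mathbb{N}$ and every
$\eta>0$ there exist $T\in(0,\infty)$ and a solution
$u\in C^\infty([0,T)\times\TT;N)$ of \eqref{equation:pde}, with values in the
ball, such that
\begin{enumerate}
\item[(i)] $\lVert u(0)-p\rVert_{C^s}<\eta$,
\item[(ii)] $\sup_{t<T}\lVert u(t)-p\rVert_{C^1}<\eta$, and
$\sup_{t<T}\lVert u(t)-p\rVert_{C^{1,\sigma}}<\infty$ for all $\sigma\in(0,1)$,
\item[(iii)] $\lVert u(t)-p\rVert_{H^2}\geqslant(T-t)^{-1}$ for $t$ close to $T$.
\end{enumerate}
The norms are taken in the coordinates $(z_1,z_2)$.
\end{theorem}

\begin{corollary}
\label{theorem:examples}
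The conclusion of Theorem~\ref{theorem:main} holds for
\begin{enumerate}
\item[(a)] real-analytic Hermitian metrics on
$\mathbb{CP}^1\times\mathbb{CP}^1$ which are arbitrarily $C^\infty$-close to the
product of the round metrics,
\item[(b)] Hermitian metrics arbitrarily $C^\infty$-close to a flat one on any
complex torus of dimension at least two,
\item[(c)] some Hermitian metric on any compact complex manifold of dimension
at least two.
\end{enumerate}
\end{corollary}

Indeed, for (a) put $h_c=|dz_c|^2/(1+|z_c|^2)^2$ and
$f_c=|z_c|^2/(1+|z_c|^2)$, and take
$(1+bf_2)h_1+h_2+2b\im(\p f_1\,\bar\p f_2)$ with small $b>0$. For (b) and (c),
take the product of \eqref{equation:metric} and a flat metric in a chart, and
use a cut-off function.

Thus the existence time in Chihara's theorem can be finite however small the
data are. For these targets there is no small energy regularity in the critical
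dimension, and a bound on the gradient does not allow one to continue a
solution. The same holds for the source $\TT\times M'$ with any closed $M'$,
since $u$ can be taken constant along $M'$. To our knowledge these are the first
singularities of the Schr\"odinger flow with bounded gradient. We do not claim
that the blow-up is stable, or that it occurs for every non-K\"ahler target.

We explain the strategy of the proof. We start from a small standing wave
$z_1\approx\ep e^{-it}(\cos x+\cos y)$. Suppose that $z_2$ contains a wave
$2ae^{-ik^2t}\cos kx$. Together they couple the frequencies
$$
(0,k^2),\qquad(\pm k,k^2-1),\qquad(\pm2k,k^2-2)
$$
resonantly, with strength $V=\ep k^2a$. The resulting system of ordinary
differential equations has the eigenvalues $\pm\mu V$, where
\begin{equation}
\mu^2=-\frac{\alpha(3\alpha+ib)}{4},\qquad \lambda:=\re\mu>0.
\label{equation:mu}
\end{equation}
So a wave of the same kind grows, with frequency $k^2$ and in the other
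direction. Its growth rate involves two derivatives of the first wave, and can
be large while the gradient $ka$ is small. We repeat this on nested time
intervals which shrink to a point. There are three difficulties. Each new wave
has to grow by more than any power of its frequency, so the errors must be
extremely small. It runs round the torus many times, so the older waves cannot
be frozen at a point. Finally, the deviation from the ideal profile must not
accumulate from one step to the next.

Building a singularity from layers, each of which amplifies the next, is an idea
of C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM} in fluid mechanics. See
\cite{openai}, \cite{ABC} and \cite{zheng} for constructions without external
force. We also use Grenier's expansion in powers of an unstable mode
\cite{grenier}, norms of Bourgain's type \cite{bourgain}, and the Coulomb gauge
\cite{uhlenbeck}. Our energy estimate is a quantitative form of Chihara's.

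The paper is organized as follows. Section~\ref{section:energy} contains the
energy estimates. In Section~\ref{section:first} we formulate the induction and
construct the first layer. Section~\ref{section:linear} solves the linearized
equation, and Section~\ref{section:next} constructs the next layer.
Theorem~\ref{theorem:main} is proved in Section~\ref{section:proof}.

\section{Energy Estimates}
\label{section:energy}
It suffices to consider maps $z=z_1e_1+z_2e_2$ into the ball. From now on
$\nabla=(\p_x,\p_y)$ and $\langle\xi\rangle=1+|\xi|$. We write
$|f|_W=\sum_\xi|\hat f(\xi)|$ for the Wiener norm on $\TT$. Constants $C$, $c$
depend only on the metric \eqref{equation:metric}.

Write this metric as $X^*H(z)X$. Then $\tau(z)=\Delta z+F(z)$, where
$$
(HF)_c=\sum_{\p\in\{\p_x,\p_y\}}
\Bigl\{\bigl(\p(H(z))\,\p z\bigr)_c
-(\p z)^*\frac{\p H}{\p\bar z_c}\,\p z\Bigr\},\qquad c=1,2.
$$
Up to terms $O(|z|^3|\nabla z|^2)$ this gives
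\begin{equation}
\begin{split}
F_1&=\kappa_1\bar z_1\nabla z_1\cdot\nabla z_1
+(\alpha+ib)\nabla|z_2|^2\cdot\nabla z_1+ibz_1|\nabla z_2|^2,\\
F_2&=\kappa_2\bar z_2\nabla z_2\cdot\nabla z_2
-ib\nabla|z_1|^2\cdot\nabla z_2-(\alpha+ib)z_2|\nabla z_1|^2.
\end{split}
\label{equation:cubic}
\end{equation}
The linearization is
$F'(z)v=2A\cdot\nabla v+B\cdot\nabla\bar v+O(|\nabla z|^2|v|)$. The matrices
$A$ and $B$ are linear in $\nabla z$ and $\nabla\bar z$, with analytic
coefficients which vanish at $z=0$. Up to terms $O(|z|^3|\nabla z|)$,
\begin{equation}
2A=\begin{pmatrix}
2\kappa_1\bar z_1\nabla z_1+(\alpha+ib)\nabla|z_2|^2
&(\alpha+ib)\bar z_2\nabla z_1+ibz_1\nabla\bar z_2\\
-ib\bar z_1\nabla z_2-(\alpha+ib)z_2\nabla\bar z_1
&2\kappa_2\bar z_2\nabla z_2-ib\nabla|z_1|^2
\end{pmatrix}.
\label{equation:A}
\end{equation}
The operator $\nabla+A$ is the pullback by $z$ of the complex linear part of the
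Levi-Civita connection. This connection preserves $h$ and $J$.

We replace $z_1$ by $e^{-i\omega t}z_1$, with a constant $\omega\in[0,2]$ chosen
in Section~\ref{section:first}. The equation becomes
$$
\cP(z):=\p_tz-i\Delta z-i\omega z_1e_1-iF(z)=0.
$$
Let $\ep>0$ be small, and put $r_z(t)=1+\ep(|\nabla^2z|_W+|\p_tz|_W)$. It is
important that $C_1$ below is independent of $s$ and $\ep$.

\begin{lemma}
\label{theorem:energy}
Let $z$ be smooth on $I\times\TT$, with $|\jn z|_W\leqslant10\ep$ and
$\int_Ir_z\,dt\leqslant Q$. Then, for $t,t'\in I$ and smooth $v$,
\begin{equation}
\lVert v(t)\rVert_{L^2}\leqslant C_1e^{C_1Q}
\bigl(\lVert v(t')\rVert_{L^2}+\lVert\cP'(z)v\rVert_{L^1(I;L^2)}\bigr).
\label{equation:L2}
\end{equation}
If moreover $\cP(z)=0$ and $\lVert z\rVert_{C^4(\TT)}\leqslant m_0$ on $I$, with
$m_0\geqslant2$, then for all $s\in\mathbb{N}$
\begin{equation}
\lVert z(t)\rVert_{H^{2s}}\leqslant m_0^{C_s}e^{C_1Q}
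(1+\lVert z(t')\rVert_{H^{2s}}).
\label{equation:tame}
\end{equation}
\end{lemma}
\begin{proof}
The function $\psi=H(z)^{1/2}v$ solves
$$
\p_t\psi=i\Delta\psi+2iA'\cdot\nabla\psi+B'\cdot\nabla\bar\psi
+O(r_z|\psi|)+H^{1/2}\cP'(z)v,
$$
where $A'$ is skew-Hermitian. The entries of $A'$ and $B'$ are sums of terms
$f(z)\nabla z$ and $f(z)\nabla\bar z$ with $f(0)=0$. Hence
$|A'|_W+|B'|_W\leqslant C\ep^2$ and
$$
|\nabla A'|_W+|\nabla B'|_W+|\jn^{-1}\p_tB'|_W\leqslant Cr_z.
$$
In $\frac{d}{dt}\lVert\psi\rVert_{L^2}^2$ the term with $A'$ is
$O(r_z\lVert\psi\rVert_{L^2}^2)$, by integration by parts. The term with $B'$ is
the real part of a bilinear form in $\overline{\hat\psi(\xi)}$ and
$\overline{\hat\psi(\xi')}$, whose symbol is a multiple of
$\widehat{B'}(\xi+\xi')\cdot\xi$. Divide this symbol by $i(|\xi|^2+|\xi'|^2)$,
and subtract the real part of the resulting form from
$\lVert\psi\rVert_{L^2}^2$. The new form has norm $O(\ep^2)$ on
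$H^{-1}\times L^2$ and on $L^2\times H^{-1}$. In its time derivative,
$i\Delta\psi$ cancels the term with $B'$. The other first order terms of
$\p_t\psi$ are $O(r_z\lVert\psi\rVert_{L^2})$ in $H^{-1}$, and $\p_tB'$ enters
only through $|\jn^{-1}\p_tB'|_W$. We obtain a quantity $\mathcal{N}(v)^2$,
comparable with $\lVert v\rVert_{L^2}^2$, such that
$$
\Bigl|\frac{d}{dt}\mathcal{N}(v)\Bigr|
\leqslant Cr_z\mathcal{N}(v)+C\lVert\cP'(z)v\rVert_{L^2}.
$$
This proves \eqref{equation:L2}.

For \eqref{equation:tame} take $v=\p_t^sz$, and use the equation to express time
derivatives by space derivatives. Both $v-(i\Delta)^sz$ and $\cP'(z)v$ are sums
of products of derivatives of $z$, each of order at most $2s-1$, with total
order at most $2s+2$. By the Gagliardo--Nirenberg inequality their $L^2$-norms
are at most $m_0^{C_s}(1+\lVert z\rVert_{H^{2s-1}})$. Interpolate $H^{2s-1}$
between $L^2$ and $H^{2s}$, and enlarge $C_s$. This gives
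$$
\lVert z\rVert_{H^{2s}}\leqslant C_s\lVert v\rVert_{L^2}+m_0^{C_s},\qquad
\lVert\cP'(z)v\rVert_{L^2}\leqslant\lVert v\rVert_{L^2}+m_0^{C_s}.
$$
Since $|I|\leqslant Q$, Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}
\label{theorem:stability}
There is a constant $C_2$ with the following property. Let $W$ be smooth on
$[t',t'']\times\TT$, and let $z''\in C^\infty(\TT)$. Suppose that
$|\jn W|_W\leqslant9\ep$, $\int r_W\,dt\leqslant Q$,
$\lVert W\rVert_{C^4(\TT)}\leqslant m_0$ with $m_0\geqslant2$, and that for all $s$
\begin{gather*}
\lVert W(t)\rVert_{H^s}\leqslant m_0^{C_s}e^{C_1Q},\qquad
\lVert z''\rVert_{H^s}\leqslant m_0^{C_s},\\
\lVert z''-W(t'')\rVert_{L^2}+\lVert\cP(W)\rVert_{L^1L^2}\leqslant e^{-Q'}.
\end{gather*}
If $Q'\geqslant C_2Q$, and $Q'/\log m_0$ is large in terms of $\ep$ and the
$C_s$, then the solution of $\cP(z)=0$, $z(t'')=z''$ exists on $[t',t'']$, and
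$$
\lVert z(t)-W(t)\rVert_{H^s}\leqslant m_0^{C_s'}e^{-Q'/4}\quad\text{for all }s.
$$
The constants $C_s'$ depend only on the sequence $(C_s)$.
\end{lemma}
\begin{proof}
Put $v=z-W$. As long as $\lVert v\rVert_{H^8}\leqslant c\ep$, the solution can be
continued by Chihara's theorem, and $r_z\leqslant Cr_W$ by the equation. We have
$$
\cP'(W)v=-\cP(W)+O(|v|^2+|\nabla v|^2),\qquad
\lVert\nabla v\rVert_{L^4}^2\leqslant C\lVert v\rVert_{L^2}\lVert v\rVert_{C^2}.
$$
The differential inequality above gives
$\lVert v\rVert_{L^2}\leqslant Ce^{CQ-Q'}$, and \eqref{equation:tame} gives
$\lVert v\rVert_{H^{2s}}\leqslant m_0^{C_s'}e^{CQ}$. Interpolation gives the
asserted bound. For $s=8$ it improves the assumption on $v$, and it shows in the
same way that this assumption holds at $t=t''$.
\end{proof}

\section{The Standing Wave and the First Layer}
\label{section:first}
We call $z$ \emph{admissible} if it is even in $x$, even in $y$, and
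$z(x+\pi,y+\pi)=(-z_1,z_2)(x,y)$. The last condition says that
\begin{equation}
\text{$\xi_x+\xi_y$ is odd on the spectrum of $z_1$, and even on that of $z_2$.}
\label{equation:parity}
\end{equation}
The operator $\cP$ and all the constructions below preserve admissibility.

On the axis $z_2=0$ we have $F_2=0$ and
$F_1=f(|z_1|^2)\bar z_1\nabla z_1\cdot\nabla z_1$, where $f$ is real and
$f(0)=\kappa_1$. So, for real $Z$, the equation $\cP(Ze_1)=0$ reads
$\Delta Z+\omega Z+f(Z^2)Z|\nabla Z|^2=0$. Among real functions such that $Ze_1$
is admissible and $Z(x,y)=Z(y,x)$, the kernel of $\Delta+1$ is spanned by
$\cos x+\cos y$. Bifurcation from this simple eigenvalue, in the Wiener algebra
with weight $\langle\xi\rangle^2e^{3|\xi|}$, gives solutions
$$
Z=Z_0+O(\ep^3),\qquad Z_0=\ep(\cos x+\cos y),\qquad
\omega=1-\tfrac34\kappa_1\ep^2+O(\ep^4).
$$

We now fix the parameters. Let $\gamma\in(0,\lambda)$ lie outside a countable
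set which depends only on $\alpha$ and $b$, and is specified in the proof of
Lemma~\ref{theorem:high}. We then choose, in this order, a large $K$, a small
$\delta$, a small $\ep\leqslant\delta$, and a large even integer $k_1$. Constants
$C_K$, $c_K$ and the symbol $O_K$ may depend on $K$, but not on $\delta$, $\ep$,
$k_1$ or the index $n$ below. By $o(1)$ we mean a quantity which tends to zero
as $k_1\to\infty$, uniformly in $n$. Put
$$
k_{n+1}=k_n^2,\qquad \ell=\lceil\log k_1\rceil^2,\qquad L_n=\ell^{\,n+10}.
$$
Take cut-off functions $\chi_1,\chi_2,\chi_3$ of Gevrey class $4/3$, with values
in $[0,1]$, such that
\begin{alignat*}{2}
\chi_1&=1\text{ on }[-K,1],&\qquad&\operatorname{supp}\chi_1\subset[-K-1,2],\\
\chi_2&=1\text{ on }[-K-1,2],&&\operatorname{supp}\chi_2\subset[-K-2,3],\\
\chi_3&=1\text{ on }(-\infty,3],&&\operatorname{supp}\chi_3\subset(-\infty,4].
\end{alignat*}
The construction will produce $V_0$, comparable with $\ep^2$, and numbers $V_n$
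with $L_n/2\leqslant V_n/V_{n-1}\leqslant2L_n$. We set $t_0=-\ell$, and for
$n\geqslant1$
$$
t_n=-K/V_{n-1},\qquad
\theta_n(t)=V_{n-1}t\,\chi_2(V_{n-1}t),\qquad \rho_n=e^{\mu_n\theta_n}.
$$
Here $\mu_n=\mu$ for $n\geqslant2$, and $\mu_1$ is a number found below with
$\re\mu_1=\lambda$ and $|\mu_1|\leqslant C$. The singular time will be $t=0$.

Functions on $\mathbb{R}\times\TT$ are expanded in the waves
$e^{i(\tau t+\xi_xx+\xi_yy)}$. We write $\lVert f\rVert$ for the total variation
of the Fourier transform of $f$. This is an algebra norm, and it bounds
$\sup_t|f(t)|_W$. We call $\Theta=\tau+|\xi|^2$ the \emph{modulation}.

\begin{definition}
\label{definition:state}
Let $k=k_n$. An admissible function $U$ on $\mathbb{R}\times\TT$ is a
\emph{state of level $n$} if, after exchanging $x$ and $y$ when $n$ is even,
$$
U=Ze_1+U'+w,\qquad
w=\sum_{\substack{(q,m)\ne(0,0)\\|q|,|m|\leqslant k^{0.01}}}
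e^{i(mkx-qk^2t)}w_{qm},
$$
and the following hold for some $a\in\mathbb{C}$ with $\ep k^2|a|=V_n$.
\begin{enumerate}
\item[(S1)] The spectra of $U'$ and of the $w_{qm}$ lie in
$|\xi|\leqslant k^{0.51}$, $|\tau|\leqslant k^{1.02}$.
\item[(S2)] $\lVert\jn U'\rVert\leqslant k_1^{-1/3}+\dots+k_n^{-1/3}$ and
$\ep(\lVert\nabla^2U'\rVert+\lVert\p_tU'\rVert)\leqslant V_n/\ell$.
\item[(S3)] $\lVert w\rVert_*:=\sum e^{2(|q|+|m|)}\lVert w_{qm}\rVert\leqslant
C_*|a|$. The terms with $(q,m)\ne(1,\pm1)$ contribute at most $k^{-1/10}|a|$.
\item[(S4)] The part with $|\xi_y|\leqslant k^{1/4}$ of the two terms
$(q,m)=(1,\pm1)$ is
$$
a\bigl(2\varphi(t)e^{-ik^2t}\cos(kx)\,e_2+E+E'\bigr),
$$
where $E$ and $E'$ are admissible, $\varphi(0)=1$, and
$$
\lVert\varphi-\rho_n\rVert\leqslant\delta^{2/3},\qquad
\lVert E\rVert\leqslant\delta,\qquad\lVert E'\rVert\leqslant\delta^2.
$$
The spectrum of $\varphi$ lies in $|\tau|\leqslant V_n/\ell$. Those of $E$ and
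$E'$ obey the same restrictions as the part being described, and
$|\Theta|\leqslant k^{1/4}$ on that of $E$.
\item[(S5)] The $L^2$-norm of $\cP(U)$ on
$\{-K-1\leqslant V_{n-1}t\leqslant2\}\times\TT$ is at most $e^{-\sqrt\ell L_n}$.
\item[(S6)] If $n=1$, then $U'$ and $w_{0m}$ are multiples of $e_1$, the $w_{1m}$
are multiples of $e_2$, and the other $w_{qm}$ vanish.
\end{enumerate}
\end{definition}

The constant $C_*$ depends only on $K$ and the metric. It is twice a common bound
for the explicit leading terms of $w/a$ in \eqref{equation:U1} and
\eqref{equation:Unew} below.

\begin{proposition}
\label{theorem:layers}
Put $U_0=Ze_1$. There are states $U_n$ of level $n\geqslant1$, and smooth
functions $W_n$ on $[t_n,t_{n+1}]\times\TT$, $n\geqslant0$, such that the
following hold on $[t_n,t_{n+1}]$.
\begin{enumerate}
\item[(W1)] $\lVert\cP(W_n)\rVert_{L^1L^2}
+\lVert(W_n-U_{n+1})(t_{n+1})\rVert_{L^2}\leqslant e^{-\sqrt\ell L_{n+1}}$.
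\item[(W2)] $\int r_{W_n}dt\leqslant Ce^{-\gamma K}L_{n+1}$, and
$\lVert W_n(t)\rVert_{H^s}\leqslant k_{n+1}^{C_s}$ for all $s$.
\item[(W3)] For $0\leqslant s\leqslant2$, both $|\jn^s(W_n-U_n)|_W$ and
$\lVert\jn^s(U_{n+1}-U_n)\rVert$ are at most
$C_K\ep^{-1}V_{n+1}k_{n+1}^{s-2}+k_{n+1}^{-1/5}$.
\item[(W4)] If $n\geqslant1$, then
$\lVert(W_n-U_n)(t_n)\rVert_{L^2}\leqslant e^{-cL_n}$ and
$\lVert W_n(t)\rVert_{H^2}\geqslant2V_n$.
\end{enumerate}
Moreover, $W_0(t_0)\to Ze_1$ in $C^\infty$ as $k_1\to\infty$.
\end{proposition}

We construct $W_0$ and $U_1$ here. The inductive step occupies the next two
sections.

\begin{proof}[Construction of the first layer]
Let $k=k_1$ and $S=L_2$. By the invariance of the metric, the linearization at
$Ze_1$ splits into two equations, and the second one is complex linear. Its first
order coefficient is the gradient of a function of $Z$. We remove it by writing
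$z_2=g_0f$, where $g_0=1+O(\ep^2)$ is a function of $Z$. The equation becomes
$\p_tf=i(\Delta+\mathcal{V})f$. By \eqref{equation:cubic}, the potential
$\mathcal{V}$ is $O(\ep^2)$, and its mean is $-(\alpha+ib)\ep^2+O(\ep^4)$.

For $m\in\mathbb{Z}$ consider functions with spectrum in
$|\xi-(mk,0)|\leqslant k^{1/4}$, with the Wiener norm weighted by
$e^{|\xi-(mk,0)|}$. We compress the linear operators to these spaces. For odd
$m$, the operator $\Delta+k^2$ has integer eigenvalues. Its kernel is spanned by
$e^{imkx}$ if $m=\pm1$, and is trivial otherwise. Therefore
$i(\Delta+k^2+\mathcal{V})$ has, for $m=\pm1$, a simple eigenvalue
$$
\nu=(b-i\alpha)\ep^2+O(\ep^4),
$$
with eigenfunction $e^{\pm ikx}+O(\ep^2)$. For all odd $m$ and all
$j\geqslant3$, its resolvent at $\nu+(j-1)\re\nu$ is $O(\ep^{-2})$. Put
$V_0=\re\nu/\lambda$, $\mu_1=\nu/V_0$, $V_1=L_1V_0$ and $a=V_1/(\ep k^2)$.

The generator of the first equation is $i(\Delta+1)$ plus a real linear first
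order operator of size $O(\ep^2)$. Reduce it to the kernel of $\Delta+1$. Up to
$O(\ep^4)$, it acts on the coefficient $P$ of $\cos x+\cos y$ and of
$\cos x-\cos y$ by
$$
P\mapsto\tfrac34i\kappa_1\ep^2(P+\bar P)\quad\text{and}\quad
P\mapsto\tfrac14i\kappa_1\ep^2(3\bar P-5P)
$$
respectively. These maps have purely imaginary spectrum. Hence the resolvent at
$j\re\nu$, $j\geqslant2$, exists for all even $m$. It gains two derivatives, and
its norm is $O(\ep^{-2})$.

We look for
$$
W_0=\Bigl(Z+\sum_{j\text{ even}}e^{jt\re\nu}f_j\Bigr)e_1
+g_0e^{i(\im\nu-k^2)t}\sum_{j\text{ odd}}e^{jt\re\nu}f_j\,e_2,
\qquad1\leqslant j\leqslant S.
$$
Here $f_j(x,y)=\sum f_{jm}$, the sum is over $|m|\leqslant j$ with
$m\equiv j\bmod2$, and $f_{jm}$ lies in the $m$-th space. We let $f_{1,\pm1}$ be
$a$ times the eigenfunctions. By the invariance of the metric, the nonlinear
terms have the same form, with the indices adding under products. We truncate
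them in $j$ and in frequency, and solve for $f_j$, $j\geqslant2$, by the above
resolvents. As a norm we take the sum over $j$ and $m$ of $S^j$ times the
weighted norm of $f_{jm}$ for odd $j$, and of $k^{-1/2}\jn^2f_{jm}$ for even $j$.
The first equation is even in $z_2$ and the second is odd. So, on a ball of
radius $r\leqslant k^{-1.9}$, the nonlinear map has size $k^{3/2+o(1)}r^2$ and
Lipschitz constant $k^{3/2+o(1)}r$. Since $a=k^{-2+o(1)}$, there is a fixed point
whose terms with $j\geqslant2$ have norm at most $k^{-1/2+o(1)}a$.

Because of the weights, the truncations leave an error $O(e^{-S})$ in $\cP(W_0)$
for $V_0t\leqslant3$. Define $U_1$ as
\begin{equation}
Ze_1+\chi_2(V_0t)(W_0-Ze_1)
+2a\bigl(\rho_1-\chi_2(V_0t)e^{\nu t}\bigr)e^{-ik^2t}\cos(kx)\,e_2,
\label{equation:U1}
\end{equation}
with the frequencies forbidden by (S1) removed. The removed part is
$O(e^{-k^{1/4}})$, together with its derivatives of order at most two. The last
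term vanishes where $\chi_2=1$. Now (S1)--(S6) hold with $E=0$ and
$\lVert E'\rVert=O_K(\ep^2)$, where $\varphi$ is $\rho_1$ truncated to
$|\tau|\leqslant V_1/\ell$ and normalized at $t=0$. Properties (W1) and (W3) are
clear. We have $r_{W_0}\leqslant C+CV_1e^{\lambda V_0t}$, which gives (W2).
Finally,
$\lVert W_0(t_0)-Ze_1\rVert_{H^s}\leqslant k^{C_s}e^{-\ell\re\nu}\to0$.
\end{proof}

\section{The Linearized Equation}
\label{section:linear}
In this section and the next, $U$ is a state of level $n\geqslant1$. By the
symmetries of the equation we may assume that $w$ oscillates in $x$ and that
$a>0$. Put
$$
k=k_n,\quad\Lambda=k^2,\quad V=V_n,\quad S=L_{n+2},\quad R=S^{3/2}.
$$
Since $V/V_0$ equals $\ell^{\,n(n+21)/2}$ up to a factor $2^{\pm n}$, and
$\log k=2^{n-1}\log k_1$, we have
\begin{equation}
\begin{gathered}
V,R=k^{o(1)},\qquad V^{-1}=o(1),\qquad\log k=o(L_n),\\
k_1^{-1/3}R^3=o(V^{1/2}),\qquad R=o(V)\ \text{ if }n\geqslant2.
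\end{gathered}
\label{equation:sizes}
\end{equation}
The new layer will have the form
\begin{equation}
v=\sum_{j=1}^S\ \sum_{|q|,|m|\leqslant j}e^{j\Phi(t)}v_{jqm},\qquad
\Phi(t)=\gamma V\int_0^t|\rho_n(t')|\,dt'.
\label{equation:formal}
\end{equation}
Note that $c_KV\leqslant\Phi'\leqslant C_KV$. The term $v_{jqm}$ oscillates like
$e^{i(m\Lambda y-q\Lambda^2t)}$. We call $(q,m)$ its \emph{cell}, and treat the
indices as formal labels. They add under products, and conjugation changes the
sign of $(q,m)$. Functions of $U$ carry the label $(0,0,0)$. The cell $(0,0)$ is
called \emph{low}, and the others \emph{high}.

In the cell $(q,m)$ we use the weight
$$
\varpi=\exp\bigl((1+d)^{2/3}-1\bigr),\qquad
d=\frac{|\tau+q\Lambda^2|}{k^2}+\frac{|\xi_x|}{k}+\frac{R^2|\xi_y-m\Lambda|}{k}.
$$
For $n=1$ the last relation in \eqref{equation:sizes} is not available, and we
use (S6) instead. In this case the first term of $d$ is replaced, for the $c$-th
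component, by
$$
R\,|\tau+q\Lambda^2-(q+1-c)k^2|/k^2.
$$
If a coefficient is multiplied by $e^{il\vartheta}$ under
$z_2\mapsto e^{i\vartheta}z_2$, its time frequency is then counted from $-lk^2$.
By the invariance of the metric, all products below respect these offsets.

The weight is submultiplicative, and $\log\varpi$ is Lipschitz in $d$. We write
$\lVert f\rVert_\varpi$ for the total variation of $\varpi\hat f$, and
$\lVert f\rVert_2$ for its $L^2$-norm. By (S1)--(S3) and (S6), $U$ has size
$O(\ep)$ even for the weight $\varpi^2$, so analytic functions of $U$ are bounded
for that weight. The set $\{d\leqslant R\}$ is called the \emph{box}, and $\Pi$
is the projection onto it. Outside the box $\varpi\geqslant e^{S-1}$. In the
double box $\{d\leqslant2R\}$ we have
\begin{equation}
|\xi_x|\leqslant2Rk,\quad|\xi_y-m\Lambda|\leqslant\frac{2k}{R},\quad
|\tau+q\Lambda^2|\leqslant
\begin{cases}2Rk^2,&n\geqslant2,\\(|q|+3)k^2,&n=1.\end{cases}
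\label{equation:box}
\end{equation}
The fixed Gevrey functions of $V_{n-1}t$ or $Vt$ used below have Fourier tails of
size $\exp(-k^{1/10})$ beyond $|\tau|=k^{1/4}$, in all our norms. This is far
smaller than $e^{-S}$, and we remove such tails without comment.

We first simplify the coefficients which come from the older layers.

\begin{lemma}
\label{theorem:gauge}
There are two matrix functions $g$, one for the high cells and one for the low
cell, which preserve admissibility, are diagonal if $n=1$, and satisfy
$\lVert\jn(g^{\pm1}-I)\rVert_\varpi\leqslant C\ep^2$ and
$$
g^{-1}\cP'(U)(g\psi)=(\p_t-i\Delta)\psi-2i\tilde A\cdot\nabla\psi
-i\tilde B\cdot\nabla\bar\psi-i\cM_w\psi+\mathcal{R}\psi.
$$
The terms on the right have the following properties.
\begin{enumerate}
\item[(a)] For the high cells, $\tilde A_y=0$, the mean of $\tilde A_x$ in $y$ is
zero, and $\lVert\tilde A\rVert\leqslant Ck_1^{-1/3}$. For the low cell,
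$\tilde A$ is skew-Hermitian and divergence free,
$\lVert\jn\tilde A\rVert\leqslant Ck_1^{-1/3}$, and
$\lVert\p_t\tilde A\rVert\leqslant k^{0.6}$.
\item[(b)] $\lVert\tilde B\rVert\leqslant C\ep^2$ and
$\lVert\nabla\tilde B\rVert+\lVert|\p_t|^{1/2}\tilde B\rVert=o(V)$.
\item[(c)] $\cM_w\psi$ is a sum of terms $c_0\nabla w^*\cdot\nabla\psi^*$ and
$w^*c_1\cdot\nabla\psi^*$, where a star denotes a component or its conjugate, and
$\lVert\jn c_0\rVert+\lVert c_1\rVert\leqslant C\ep$. Up to errors $C\ep^3$ in
this norm of the coefficients, its complex linear part is
\begin{equation}
\begin{split}
(\cM^0_w\psi)_1&=\{(\alpha+ib)\bar w_2\nabla Z_0+ibZ_0\nabla\bar w_2\}
\cdot\nabla\psi_2\\
&\qquad+2\kappa_1(Z_0\nabla w_1+\bar w_1\nabla Z_0)\cdot\nabla\psi_1,\\
(\cM^0_w\psi)_2&=-\{ibZ_0\nabla w_2+(\alpha+ib)w_2\nabla Z_0\}\cdot\nabla\psi_1\\
&\qquad-ib\nabla\{Z_0(w_1+\bar w_1)\}\cdot\nabla\psi_2.
\end{split}
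\label{equation:model}
\end{equation}
\item[(d)] $\mathcal{R}$ is a first order operator. Its coefficients of order zero
are $o(V)$, and those of order one are at most $k^{-3+o(1)}$, in
$\lVert\cdot\rVert_\varpi$.
\end{enumerate}
The spectra of $\tilde A,\tilde B,c_0,c_1$ lie in $|\xi|\leqslant k^{0.55}$,
$|\tau|\leqslant k^{1.1}$.
\end{lemma}
\begin{proof}
Let $U^\flat=Ze_1+U'$ and $A=A(U^\flat)$. Let $\mathscr{B}$ be the algebra with
the weight
$$
p(\tau,\xi)\exp\Bigl(\frac{|\xi|}{k^{0.51}}+\frac{|\tau|}{k^{1.02}}\Bigr),\qquad
p=\langle\xi\rangle+\frac{\ep^2\ell}{V}(|\xi|^2+|\tau|).
$$
By (S1) and (S2), $\lVert U^\flat\rVert_{\mathscr{B}}\leqslant C\ep$. The bilinear
maps $\p_y^{-1}(f\p_yf')$, $\p_x^{-1}(f\p_xf')$ and
$\Delta^{-1}\operatorname{div}(f\nabla f')$, with the zero modes omitted, are
bounded on $\mathscr{B}$. Indeed, their symbols are at most the smaller of the two
input values of $p$, and the output value of $p$ is at most four times the larger.

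For the high cells, solve $g'=I-\p_y^{-1}(A_yg')$ by contraction in the even part
of $\mathscr{B}$. Since $A_yg'$ is odd in $y$, it has mean zero, and
$\p_yg'+A_yg'=0$. Let $A'$ be the mean in $y$ of $g'^{-1}(\p_xg'+A_xg')$. It is
odd in $x$, so we can solve $\p_xg''+A'g''=0$ for $g''(t,x)$ in the same way. Take
$g=g'g''$.

For the low cell, the change of frame $H(U^\flat)^{-1/2}$ turns $A$ into a
skew-Hermitian $A''$. Solve
$$
\Xi=-\Delta^{-1}\operatorname{div}
\bigl(e^{-\Xi}\nabla e^{\Xi}-\nabla\Xi+e^{-\Xi}A''e^{\Xi}\bigr)
$$
for a skew-Hermitian $\Xi$ by contraction, and take
$g=H(U^\flat)^{-1/2}e^{\Xi}$.

In both cases $\lVert g^{\pm1}-I\rVert_{\mathscr{B}}\leqslant C\ep^2$. Thus
$\nabla^2g$ and $\p_tg$ are $O(V/\ell)$, and $\tilde A=g^{-1}(\nabla g+Ag)$ has
the algebraic properties in (a). The curvature $\Omega$ of $\nabla+A$ is an
alternating form evaluated on $\p_xU^\flat$ and $\p_yU^\flat$. Since $\p_xZe_1$
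and $\p_yZe_1$ are real multiples of $e_1$, we have
$\lVert\Omega\rVert\leqslant C\lVert\nabla U'\rVert\leqslant Ck_1^{-1/3}$. The
mean of $\tilde A$ vanishes by parity, and
$$
\p_x\tilde A_y-\p_y\tilde A_x+[\tilde A_x,\tilde A_y]=g^{-1}\Omega g.
$$
This gives the bounds by $k_1^{-1/3}$. The remaining bounds in (a) and (b) hold
because the entries of $\tilde A$ and $\tilde B$ are sums of terms $f\nabla f'$
with $\lVert f\rVert_{\mathscr{B}}\lVert f'\rVert_{\mathscr{B}}\leqslant C\ep^2$.

Finally, expand $A(U)$ and $B(U)$ in $w$. The linear terms form $\cM_w$, and
\eqref{equation:model} follows from \eqref{equation:A}. The higher terms are
$O(\lVert w\rVert_\varpi\lVert\jn w\rVert_\varpi)$, and go into $\mathcal{R}$. So
do the exponentially small tails outside $|\xi|\leqslant k^{0.55}$,
$|\tau|\leqslant k^{1.1}$.
\end{proof}

Put $\cL_j=g^{-1}\cP'(U)g+j\Phi'$, so that
$\cP'(U)(e^{j\Phi}g\psi)=e^{j\Phi}g\cL_j\psi$. This operator couples the cell
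$(q,m)$ only with $(-q,-m)$. For fixed $j$, and for families indexed by the high
cells with $|q|,|m|\leqslant j$, set
$$
\lVert\psi\rVert_X=\sum_{q,m}
\bigl\lVert(j+|\Theta|/V)^{1/2}\psi_{qm}\bigr\rVert_\varpi,\qquad
\lVert f\rVert_Y=\frac1V\sum_{q,m}
\bigl\lVert(j+|\Theta|/V)^{-1/2}f_{qm}\bigr\rVert_\varpi.
$$
We write $(c;\xi_x,\xi_y)$ for the Fourier mode $\xi$ of the $c$-th component. In
a high cell $(m^2,m)$, join modes by the edges
\begin{equation}
\begin{split}
(1;\pm mk,\eta)&\leftrightarrow(2;\pm(m-e)k,\eta+e),\qquad e\in\{1,-1\},\\
(1;e,\eta)&\leftrightarrow(2;\pm k,\eta),\qquad e\in\{1,-1\}.
\end{split}
\label{equation:edges}
\end{equation}
The connected components of this graph are called \emph{blocks}. Their size is
bounded. A mode which lies on no edge is a block by itself.

\begin{lemma}
\label{theorem:high}
Let $1\leqslant j\leqslant S$. On the high cells there is a real linear operator
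$G_j$, which takes functions with spectrum in the boxes to functions with spectrum
in the double boxes, such that
$$
\Pi\cL_jG_jf=f,\qquad\lVert G_jf\rVert_X\leqslant C_K\lVert f\rVert_Y.
$$
Moreover $\lVert G_1-G_1^0\rVert_{Y\to X}\leqslant C_K\delta^{2/3}$, where $G_1^0$
preserves every block.
\end{lemma}
\begin{proof}
We estimate operators from $X$ to $Y$ on the double boxes. Let
$D=|\Theta_\inn|+|\Theta_\out|$ be the sum of the moduli of the input and output
modulations. Since $X$ and $Y$ are of $L^1$ type, it suffices to bound the symbol
divided by $(jV)^{1/2}(jV+D)^{1/2}$, and to integrate against the weighted Fourier
transforms of the coefficients.

\emph{Step 1. Nonresonant terms.}
The operator $\mathcal{R}$ has norm $o(1)$. By \eqref{equation:box},
\begin{equation}
|\Theta|\geqslant\tfrac12|q-m^2|\Lambda^2\quad\text{in the cell }(q,m).
\label{equation:offshell}
\end{equation}
An antilinear first order term maps $(q,m)$ to $(-q,-m)$. Then
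$D\geqslant c(1+m^2)\Lambda^2$, while $|\xi|\leqslant(1+|m|)\Lambda$. So its norm
is $O(V^{-1/2})$. In a cell with $q\ne m^2$, the complex linear first order terms
have norm $O(S/\Lambda)$. It remains to consider complex linear terms in cells with
$q=m^2\ne0$. There $m^2\leqslant j$.

Let $(\sigma,\zeta)$ be a frequency of $\tilde A_x$. Then $\zeta_y\ne0$, and
$$
\Theta_\out-\Theta_\inn=\sigma+2\xi\cdot\zeta+|\zeta|^2
=2\xi_y\zeta_y+O(k^{1.6}).
$$
Thus $D\geqslant k^2$, and $\tilde A_x\p_x$ has norm
$O(k_1^{-1/3}RV^{-1/2})=o(1)$.

\emph{Step 2. The size of $\cM_w$.}
Let $(\vartheta,\kappa)$ be a frequency of $w^*$, and $(\sigma,\zeta)$ one of
$c_0$ or $c_1$. Then
\begin{equation}
\Theta_\out-\Theta_\inn
=\vartheta+\sigma+2\xi\cdot(\kappa+\zeta)+|\kappa+\zeta|^2.
\label{equation:resonance}
\end{equation}
The terms with $c_1$ have symbol $O(|m|k^2)$. Those with $c_0$ have symbol
$\kappa\cdot\xi$. It is at most $k^{2.6}$, by (S1) and \eqref{equation:box}.
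Together with \eqref{equation:resonance}, this gives
$$
|\kappa\cdot\xi|\leqslant
C\bigl(|\vartheta|+|\kappa|^2+|m|k^2\langle\zeta\rangle+k^{1.3}D^{1/2}\bigr).
$$
Since $\ep k^2a=V$, we obtain in the cell $(m^2,m)$
\begin{equation}
\lVert\cM_w\rVert_{X\to Y}\leqslant C\,\frac{|m|}{j}\,
\frac{\lVert w\rVert_*}{a}+o(1).
\label{equation:Mbound}
\end{equation}
The same estimate holds for each of the parts of $w$ named in (S3) and (S4). It
also shows two further facts. The interactions with $D\geqslant k^{1/2}$
contribute only $o(1)$. The error made in replacing $\cM_w$ by $\cM_w^0$ is
$O_K(\ep^2)$.

In $\cM_w^0$ we have $\sigma=0$ and $|\zeta|=1$. By (S3), only the terms
$(1,\pm1)$ of $w$ matter. Their part with $|\kappa_y|>k^{1/4}$ has
$D\geqslant k^2$ by \eqref{equation:resonance}. Therefore, on the high cells,
\begin{equation}
\cL_j=\p_t-i\Delta+j\Phi'-i\cM^0_{\varphi w^0}-i\cM^0_{aE}+O_K(\delta^2),
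\label{equation:reduced}
\end{equation}
where $w^0=2ae^{-ik^2t}\cos(kx)\,e_2$. At the cost of $O_K(\delta^{2/3})$ we may
drop $E$ and replace $\varphi$ by $\rho_n$.

\emph{Step 3. The resonant interactions.}
The operator $\cM^0_{\rho_nw^0}$ couples $(1;\xi)$ with
$(2;\xi+(e'k,0)+\zeta)$, where $e'=\pm1$. In either direction, $D<k^{1/2}$
requires
$$
|\xi+(e'k,0)+\zeta|^2-|\xi|^2=k^2+O(k^{1/2}).
$$
If $\zeta=(0,e)$, this reads $e'k\xi_x+e\xi_y=O(k^{1/2})$. Since
$\xi_y=mk^2+o(k)$, it forces $\xi_x=-ee'mk$. If $\zeta=(e,0)$, it forces
$\xi_x=-e$. These are exactly the edges \eqref{equation:edges}.

Suppose that $j<j_0$, where $j_0$ depends only on $K$ and is chosen below. If a
mode on an edge has $|\Theta|<k^{1/2}$, then \eqref{equation:box} gives
$|\xi_y-m\Lambda|\leqslant R_0$. Here $R_0=C_KR$ if $n\geqslant2$, and $R_0=C_K$
if $n=1$. In both cases $R_0=o(V)$. We keep the couplings along the edges in the
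blocks which meet $|\xi_y-m\Lambda|\leqslant R_0$, and we drop all others. The
error is $o(1)$.

In such a block the numbers $|\xi|^2+(2-c)k^2$ differ from a common value $\nu_0$
by $o(V)$. Factor $e^{-i(\nu_0-(2-c)k^2)t}$ out of the $c$-th component. Up to
$o(1)$, the operator in the block becomes $\cL^0(\theta_n(t))$, where
$$
\cL^0(\theta)=\p_t+V\bigl(j\gamma e^{\lambda\theta}
-e^{\mu_n\theta}M_+-e^{\bar\mu_n\theta}M_-\bigr).
$$
The constant matrix $M_+$ maps the first component to the second, and $M_-$ maps
the second to the first. By \eqref{equation:model}, they depend only on $\alpha$,
$b$, $m$ and the shape of the block. So only countably many pairs $M_\pm$ occur.
\emph{We choose $\gamma$ so that no positive integer multiple of it is the real
part of an eigenvalue of any $M_++M_-$.} On the other modes, and on all modes if
$j\geqslant j_0$, we put
$\cL^0(\theta)=\p_t-i\Delta+j\gamma Ve^{\lambda\theta}$.

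\emph{Step 4. Inversion.}
For real $\theta$, the matrix $e^{\mu_n\theta}M_++e^{\bar\mu_n\theta}M_-$ is
unitarily similar to $e^{\lambda\theta}(M_++M_-)$. By the choice of $\gamma$, the
constant coefficient operator $\cL^0(\theta)$ has an inverse $G(\theta):Y\to X$ of
norm at most $C_K$ for $\theta\in[-K-2,3]$. This inverse extends holomorphically
to a complex neighborhood of the interval which depends only on $K$. With a
contour in that neighborhood, put
$$
G_j^0=\frac{1}{2\pi i}\oint\frac{1}{\theta-\theta_n(t)}\,G(\theta)\,d\theta.
$$
This operator preserves the blocks and has norm at most $C_K$. By Cauchy's
formula, $\cL^0(\theta_n(t))G_j^0$ is the identity plus the term in which $\p_t$
falls on $\theta_n$. That term has norm $O_K(V_{n-1}/V)=o(1)$.

When there is no coupling, the bound for $G_j^0$ does not depend on $j$ or $j_0$.
By \eqref{equation:Mbound} and $m^2\leqslant j$, we then have
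$\lVert\Pi\cL_jG_j^0-I\rVert\leqslant C_Kj^{-1/2}+o(1)$. We fix $j_0$ so that this
is less than $1/2$ for $j\geqslant j_0$. For $j<j_0$, Steps 1--3 give the bound
$C_K\delta^{2/3}$. In both cases $G_j=G_j^0(\Pi\cL_jG_j^0)^{-1}$ has the required
properties.
\end{proof}

In the low cell the first order terms are not perturbative, and we use an energy
estimate. There the wave $w$ only moves frequencies from $|\xi_x|\approx k$ to
$\xi_x\approx0$, so it causes no exponential growth.

\begin{lemma}
\label{theorem:low}
Let $1\leqslant j\leqslant S$. In the low cell, $\Pi\cL_j$ is invertible on the
$L^2$-functions with spectrum in the box. Its inverse $G_j$ satisfies
$$
\lVert G_jf\rVert_2+k^{-3/2}\lVert G_jf\rVert_\varpi
\leqslant k^{o(1)}\lVert f\rVert_2.
$$
\end{lemma}
\begin{proof}
We allow any real $j\geqslant1$. Let $\Pi\cL_j\psi=f$. By
Lemma~\ref{theorem:gauge}, all the terms of $\cL_j$ other than
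$\p_t-i\Delta+j\Phi'$ have size at most $C_K(V+|\xi_\out|)$. Hence
\begin{equation}
\Bigl\lVert\frac{\Theta}{V+|\xi|}\psi\Bigr\rVert_2\leqslant C_K\mathcal{S},\qquad
\mathcal{S}=V^{-1}\lVert f\rVert_2+j\lVert\psi\rVert_2.
\label{equation:elliptic}
\end{equation}
Let $\beta_0>0$ be small depending on $K$. Take a smooth even function $\beta$
with values in $[\beta_0,1]$, equal to $\beta_0$ on $[0,1/4]$ and to $1$ on
$[1/2,\infty)$. Let $p$ be the multiplier $\varpi\beta(\xi_x/k)$. We compute
$\re(pf,p\psi)$ in $L^2(\mathbb{R}\times\TT)$ term by term.

The term $\p_t-i\Delta$ contributes nothing. The terms $j\Phi'$ and $\mathcal{R}$
together contribute at least $c_KjV\lVert p\psi\rVert_{L^2}^2$, with $c_K$
independent of $\beta_0$. The operator $i\tilde A\cdot\nabla$ is skew-adjoint, so
only its commutator with $p$ matters. By \eqref{equation:box} and
\eqref{equation:sizes}, this has size
$$
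C_K\bigl(R^3\lVert\nabla\tilde A\rVert
+R^2k^{-1}\lVert\p_t\tilde A\rVert\bigr)=o(V).
$$

Next consider $\tilde B\cdot\nabla\bar\psi$. Let
$r=\max(|\xi_\inn|,|\xi_\out|)$, and let $\sigma$ be the time frequency of
$\tilde B$. Then
$\Theta_\inn+\Theta_\out=\sigma+|\xi_\inn|^2+|\xi_\out|^2$. So either
$r\leqslant V^{1/2}$, or $r\leqslant C|\sigma|^{1/2}$, or one of the two
frequencies satisfies $r\leqslant CV^{1/2}|\Theta|/(V+|\xi|)$. By
Lemma~\ref{theorem:gauge}\,(b) and \eqref{equation:elliptic}, the contribution is
$o(V)\mathcal{S}\lVert\psi\rVert_2$.

In $\cM_w$, the terms of $w$ other than $(1,\pm1)$ have size $o(V)$ by (S3). The
terms $(1,\pm1)$ have size at most $C_KV(|s_\inn|+o(1))$, where $s=\xi_x/k$. If
one of the two modulations exceeds $k^2/R$ in modulus, then
\eqref{equation:elliptic} bounds their contribution by
$o(V)\mathcal{S}\lVert\psi\rVert_2$. Otherwise we have, up to errors $o(R^{-1})$
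in the linear relations and $O(R^{-1})$ in the quadratic ones,
\begin{alignat*}{3}
|s_\out-s_\inn|&=1,&\quad|s_\out^2-s_\inn^2|&=1&\quad&
\text{for the complex linear terms},\\
|s_\out+s_\inn|&=1,&s_\out^2+s_\inn^2&=1&&\text{for the antilinear terms}.
\end{alignat*}
In both cases one of $|s_\inn|$, $|s_\out|$ is $o(1)$, and the other is $1+o(1)$.
If $s_\inn=o(1)$, the term has size $o(V)$. If $s_\out=o(1)$, then
$p_\out/p_\inn\leqslant C\beta_0$, and the contribution is at most
$C_K\beta_0V\lVert p\psi\rVert_{L^2}^2$.

For small $\beta_0$ we conclude that
$jV\lVert\psi\rVert_2\leqslant C_K\lVert f\rVert_2$. On the box, $\Pi\cL_j$ is a
bounded operator, and it is invertible for very large $j$. The method of
continuity gives invertibility for all $j\geqslant1$. By
\eqref{equation:elliptic},
$\lVert(1+|\Theta|/k)\psi\rVert_2\leqslant k^{o(1)}\lVert f\rVert_2$. The box
contains $O(k^2)$ values of $\xi$, and $\int(1+|\Theta|/k)^{-2}d\tau=2k$. The
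Cauchy--Schwarz inequality gives the bound for $\lVert\psi\rVert_\varpi$.
\end{proof}

\section{The Next Layer}
\label{section:next}
In this section we construct $W_n$ and $U_{n+1}$, and so complete the proof of
Proposition~\ref{theorem:layers}. There are three steps. Put
$$
a'=\frac{L_{n+1}V}{\ep\Lambda^2}=k^{-4+o(1)}.
$$

\begin{proof}[The unstable wave]
In the cell $(1,1)$ consider the \emph{main block}
$$
(2;0,\Lambda),\qquad(1;\pm k,\Lambda-1),\qquad(2;\pm2k,\Lambda-2).
$$
The values of $|\xi|^2$ on it are $\Lambda^2$, $\Lambda^2-k^2+1$ and
$\Lambda^2+4$. Let $P_0,P_1,P_2$ be the amplitudes of a function which is even in
$x$. By \eqref{equation:model}, $M_++M_-$ maps $(P_0,P_1,P_2)$ to
$$
\Bigl(i\alpha P_1,\ \frac i2(\alpha+ib)P_0+\frac i2(ib-\alpha)P_2,\
-\frac i2\alpha P_1\Bigr).
$$
By \eqref{equation:mu}, $(1,\mu/(i\alpha),-1/2)$ is an eigenvector with eigenvalue
$\mu$. We therefore put
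\begin{gather*}
\psi^0=a'\chi_3(Vt)e^{(\mu-\gamma)Vt}\Psi,\qquad
f^0=a'V\chi_3'(Vt)e^{(\mu-\gamma)Vt}\Psi,\\
\begin{split}
\Psi&=2e^{-i\Lambda^2t}\{\cos(\Lambda y)-\cos(2kx)\cos((\Lambda-2)y)\}\,e_2\\
&\qquad+\frac{4\mu}{i\alpha}\,e^{-i(\Lambda^2-k^2)t}
\cos(kx)\cos((\Lambda-1)y)\,e_1.
\end{split}
\end{gather*}
Since $\gamma<\lambda$, we have $\lVert\psi^0\rVert_X\leqslant Ca'$, with $C$
independent of $K$. The functions $\varphi$ and $|\rho_n|$ equal $1$ at $t=0$, and
their frequencies are $o(V)$ up to tails of size $o(1)$. By the continuity of
translations in $L^1$, we may replace them by $1$ when they multiply $\psi^0$,
with an error $o(a')$. So \eqref{equation:reduced} gives
$$
\cL_1\psi^0-f^0=-i\cM^0_{aE}\psi^0+O_K(\delta^2a')\quad\text{in }Y.
$$
Put $\psi^1=\psi^0-G_1\Pi(\cL_1\psi^0-f^0)$. Then $\Pi(\cL_1\psi^1-f^0)=0$, where
$f^0$ vanishes for $Vt\leqslant3$. By Lemma~\ref{theorem:high},
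\begin{equation}
\psi^1=\psi^0+iG_1^0\Pi\cM^0_{aE}\psi^0+O_K(\delta^{5/3}a')\quad\text{in }X.
\label{equation:psi1}
\end{equation}
The middle term is $O_K(\delta a')$, which is too large to be put into the next
$E$. The following observation prevents the errors from accumulating.

\emph{Up to $o(a')$, the part of the middle term with $|\xi_x|\leqslant k^{1/2}$
lies on the modes $(2;0,\pm\Lambda)$.}

By symmetry we consider only the cell $(1,1)$. Call a mode \emph{relevant} if its
block contains a mode with $|\xi_x|\leqslant k^{1/2}$. Since $G_1^0$ preserves the
blocks, it suffices to show that the relevant part of $\cM^0_{aE}\psi^0$ lies in
the main block, up to $o(a')$ in $Y$. We may assume that $D<k^{1/2}$. The input is
$\xi=(sk,\Lambda-|s|)$, where $|s|\leqslant2$. A frequency of $E$ has
$|\kappa_x|=k+l$ with $|l|\leqslant k^{0.51}$, and its time frequency is
$-(k+l)^2+O(k^{1/2})$ by (S4). The output is $\xi'=(s'k+r,\Lambda+\eta)$, where
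$s'=s\pm1$, $r=\pm l+\zeta_x$ and $\eta=O(k^{1/4})$. Let $e=1$ for the terms with
$E$, and $e=-1$ for those with $\bar E$. Then
$|\xi'|^2-|\xi|^2=e(k+l)^2+O(k^{1/2})$. Separating the multiples of $k^2$, we get
\begin{equation}
s'^2+2\eta=s^2-2|s|+e,\qquad 2s'kr+r^2=e(2kl+l^2)+O(k^{1/2}).
\label{equation:selection}
\end{equation}
A relevant output has either $r=0$, or $s'=0$ and $|r|\leqslant k^{1/2}$. In both
cases the second relation forces $l=0$, so that $r=\zeta_x\in\{0,\pm1\}$. We go
through the terms of \eqref{equation:model}, using the first relation and
\eqref{equation:parity}.

(1) The term with $\bar E_2$ has $s\in\{0,\pm2\}$ and $e=-1$. A relevant output is
$(1;\pm k,\Lambda-1)$. The term with $E_2$ has $s=\pm1$ and $e=1$. A relevant
output is $(2;\pm2k,\Lambda-2)$ or $(2;r,\Lambda)$, and $r=0$ by parity. All of
these are in the main block.

(2) The terms in which $E_1$ or $\bar E_1$ acts on $\psi_2$ have
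$s\in\{0,\pm2\}$. A relevant output is $(2;\pm k,\Lambda+\eta)$ with $1+2\eta=e$.
By parity $\eta=0$. The symbol is a multiple of $(\xi'-\xi)\cdot\xi$. This equals
$0$ if $s=0$, and $-4$ if $s=\pm2$, whereas the size which matters is $k^2$.

(3) The terms in which $E_1$ or $\bar E_1$ acts on $\psi_1$ have $s=\pm1$, and a
relevant output has $s'=0$. If $e=1$, then $\eta=0$, and $r=\pm1$ by parity. Hence
$\kappa=(-sk,1)$, and the symbol of $Z_0\nabla E_1\cdot\nabla$ is a multiple of
$\kappa\cdot\xi=-1$. If $e=-1$, then $\eta=-1$ and $r=0$. This interaction involves
only the mean in $y$ of $\bar E_1\p_yZ_0$, which is zero since $E$ is even in $y$.

This proves the observation.
\end{proof}

\begin{proof}[The nonlinear correction]
Write $v_{jqm}=g\psi_{jqm}$ in \eqref{equation:formal}, with the matrix $g$ which
belongs to the cell, and put
$$
\tn{\psi}=\sum_jS^j\Bigl(\lVert(\psi_{jqm})_{(q,m)\ne(0,0)}\rVert_X
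+k^{-1/4}\lVert\psi_{j00}\rVert_2+k^{-7/4}\lVert\psi_{j00}\rVert_\varpi\Bigr).
$$
Expand $i\{F(U+v)-F(U)-F'(U)v\}$ as $\sum e^{j\Phi}f_{jqm}$. Multiply the terms
$f_{j00}$ by $\chi_1(V_{n-1}t)$, and define
$\mathcal{T}(\psi)_j=G_j\Pi g^{-1}f_j$ for $j\leqslant S$. We claim that
\begin{equation}
\tn{\mathcal{T}(\psi)}\leqslant k^{15/4+o(1)}r^2
\qquad\text{if }\ \tn{\psi}\leqslant r\leqslant k^{-3.99},
\label{equation:quadratic}
\end{equation}
and that the Lipschitz constant on this ball is at most $k^{15/4+o(1)}r$. Both
follow from the multilinear estimates below, in which we omit factors $k^{o(1)}$.

In $\lVert\cdot\rVert_\varpi$, a high factor has size $r$ and its gradient $k^2r$.
A low factor has size $k^{7/4}r$ and its gradient $k^{11/4}r$. In
$\lVert\cdot\rVert_2$ the last two bounds improve by $k^{-3/2}$. Also,
$\lVert\chi_1f\rVert_2\leqslant k^{o(1)}\lVert f\rVert_\varpi$ by Young's
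inequality. By analyticity, the terms of degree at least three have total size
$k^{29/4}r^3$, which is acceptable. There are three kinds of quadratic terms.

(1) Two low factors give at most $k^4r^2$ in $\lVert\cdot\rVert_2$. So do two high
factors with a low output. The factor $k^{-1/4}$ in $\tn{\cdot}$ gives
\eqref{equation:quadratic}.

(2) Consider two high factors with a high output. The three cells cannot all
satisfy $q=m^2$. Indeed, for nonzero $m$ and $m'$, the equations
$\pm(m^2+m'^2)=(m+m')^2$ are impossible, and $m^2-m'^2=(m-m')^2$ gives a low
output. So \eqref{equation:offshell} gains $k^{-2}$, and the size is $k^2r^2$.

(3) A low factor and a high factor give at most $k^{15/4}r^2$, except possibly
when both are differentiated in $y$. Then the symbol is $\xi_y\xi_y'$, where $\xi$
is the high frequency and $\xi'$ the low one, and it is at most $k^3$. If the high
factor is conjugated, \eqref{equation:offshell} gains $k^{-2}$. The part of the
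coefficient which involves $w$ gains $k^{-2}$ as well. For the rest of the
coefficient, with spatial frequency $\zeta$, the identity
\eqref{equation:resonance} and \eqref{equation:box} give
$|\xi_y\xi_y'|\leqslant D+k^2\langle\zeta\rangle$. Hence
$|\xi_y\xi_y'|\leqslant k^{3/2}D^{1/2}+k^2\langle\zeta\rangle$. The norms $X$ and
$Y$ absorb $D^{1/2}$, and the size is again $k^{15/4}r^2$.

This proves the claim. We also have to correct the old error
$f^{\mathrm{old}}=\chi_1(V_{n-1}t)\cP(U)$. Its $L^2$-norm is at most
$e^{-\sqrt\ell L_n}$ by (S5), and its $L^2$-norm with the weight $\varpi^2$ is at
most $k^C$. Hence
$\lVert f^{\mathrm{old}}\rVert_2\leqslant k^Ce^{-\sqrt\ell L_n/2}$. On its support
$e^{-\Phi}=\exp(-\chi_2(V_{n-1}t)\Phi)$, and the norm $\lVert\cdot\rVert_\varpi$
of the last function is at most $e^{C_KL_n}$. Therefore
$\psi^2=-G_1\Pi g^{-1}e^{-\Phi}f^{\mathrm{old}}$, with the label $(1,0,0)$,
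satisfies $\tn{\psi^2}\leqslant k^{-10}$.

By contraction, the equation $\psi=\psi^1+\psi^2+\mathcal{T}(\psi)$ has a solution
with
\begin{equation}
\tn{\psi-\psi^1}\leqslant k^{-1/4+o(1)}a'.
\label{equation:correction}
\end{equation}
Put $W_n=U+v$. For $t_n\leqslant t\leqslant3/V$ we have $\chi_1(V_{n-1}t)=1$,
$f^0=0$ and $e^\Phi\leqslant C$. On this interval $\cP(W_n)$ consists only of the
terms with $j>S$ and of the parts removed by $\Pi$. They are at most $k^C$ in norms
which carry the weights $S^j$ and $\varpi$. Hence
\begin{equation}
\lVert\cP(W_n)\rVert_{L^2([t_n,3/V]\times\TT)}\leqslant k^Ce^{-S}.
\label{equation:residual}
\end{equation}
Since $S=\ell L_{n+1}$, this is much smaller than $e^{-\sqrt\ell L_{n+1}}$.
\end{proof}

\begin{proof}[The new state]
Define
\begin{equation}
U_{n+1}=U+\Pi\Bigl\{\chi_2(Vt)v
+2a'\bigl(\rho_{n+1}-\chi_2(Vt)e^{\mu Vt}\bigr)
e^{-i\Lambda^2t}\cos(\Lambda y)\,e_2\Bigr\}.
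\label{equation:Unew}
\end{equation}
With $L=V/V_{n-1}$ we have
\begin{equation}
\Phi(t)=\frac{\gamma L}{\lambda}\bigl(e^{\lambda Vt/L}-1\bigr)
\quad\text{for }t_n\leqslant t\leqslant3/V.
\label{equation:Phi}
\end{equation}
So $\lVert\chi_2(Vt)e^{j\Phi}\rVert_\varpi\leqslant C_K^j$, and
$\chi_2(Vt)(e^{\Phi}-e^{\gamma Vt})$ is a multiplier of norm $o(1)$ on $X$. Where
$\chi_2(Vt)=1$, the difference $U_{n+1}-W_n$ is the part removed by $\Pi$. It is at
most $k^Ce^{-S}$, together with its derivatives of order at most two. With
\eqref{equation:residual}, this gives (W1) and (S5).

The new $U'$ is $U'+w$ plus the low cell of the new layer, and the new $w$ is the
sum of the high cells. Condition (S1) follows from \eqref{equation:box}. By
\eqref{equation:correction}, the low cell has norm at most $k^{-5/2+o(1)}$. So its
gradient is at most $k^{-3/2+o(1)}$, and its second derivatives and its time
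derivative are at most $k^{-1/2+o(1)}$. Also
$\lVert\jn w\rVert\leqslant k^{-1+o(1)}$ and
$\ep(\lVert\nabla^2w\rVert+\lVert\p_tw\rVert)\leqslant C_KV$. This gives (S2). The
high cells other than $(1,\pm1)$ contribute at most $\Lambda^{-1/8+o(1)}a'$, by
\eqref{equation:correction} and \eqref{equation:offshell}. The cells $(1,\pm1)$
differ by $O_K(\delta a')$ from the leading term, in which $v$ is replaced by
$a'e^{\mu Vt}\Psi$. This gives (S3) and (W3), since the new amplitude $a$ will be
$(1+O_K(\delta))a'$.

We check (S4). Replacing $v$ by $e^{\gamma Vt}\psi^1$ changes the cells $(1,\pm1)$
by $O_K(\ep^2a')$ in $\lVert\cdot\rVert$, and we put this change into $E'$. After
that, by \eqref{equation:psi1} and the observation which follows it, the part with
$|\xi_x|\leqslant k^{1/2}=\Lambda^{1/4}$ is
$$
2a'\tilde\varphi(t)e^{-i\Lambda^2t}\cos(\Lambda y)\,e_2+O_K(\delta^{5/3}a')
\quad\text{in }X,
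$$
where $\lVert(1+|\tau|/V)^{1/2}(\tilde\varphi-\rho_{n+1})\rVert=O_K(\delta)$. The
part of $\tilde\varphi$ with $|\tau|>VL_{n+1}/(2\ell)$ is $o(1)$, and the part of
the remainder with $|\Theta|>\Lambda^{1/4}$ is $o(a')$. We move both into $E'$. Now
take $a=a'\tilde\varphi(0)$, $\varphi=\tilde\varphi/\tilde\varphi(0)$ and
$V_{n+1}=\ep\Lambda^2|a|$. Then $V_{n+1}/V=(1+O_K(\delta))L_{n+1}$, and
$$
\lVert\varphi-\rho_{n+1}\rVert\leqslant C_K\delta\leqslant\delta^{2/3},\quad
\lVert E\rVert\leqslant C_K\delta^{5/3}\leqslant\delta,\quad
\lVert E'\rVert\leqslant C_K\ep^2\leqslant\delta^2.
$$
So $U_{n+1}$ is a state of level $n+1$.

It remains to prove (W2) and (W4). For small $\delta$ we have
$\lVert\psi^1\rVert_X\leqslant Ca'$ with $C$ independent of $K$. Hence
$r_{W_n}\leqslant C_KV+CV_{n+1}e^{\Phi}$ on $[t_n,0]$. By \eqref{equation:Phi} and
dominated convergence in the variable $Vt$,
$$
\int_{t_n}^{t_{n+1}}r_{W_n}dt\leqslant C_KL_n
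+CL_{n+1}\bigl(e^{-\gamma K}+o(1)\bigr)\leqslant Ce^{-\gamma K}L_{n+1}.
$$
The bounds in $H^s$ follow from \eqref{equation:box} and the exponential decay of
$\hat g$. If $\lambda K\geqslant1$, then \eqref{equation:Phi} gives
$\Phi(t_n)\leqslant-cL_n$ with $c$ independent of $K$. This is the first part of
(W4). Finally, by (S4), the coefficient of $U(t)$ at the mode $(2;k,0)$ has modulus
at least $a(e^{-\lambda K}-C\delta^{2/3})$ on $[t_n,0]$. The new layer changes it by
at most $k^{-5/2+o(1)}=o(a)$. Thus
$\lVert W_n(t)\rVert_{H^2}\geqslant c_KV/\ep\geqslant2V$. This completes the proof of
Proposition~\ref{theorem:layers}.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof}
We pass from the $W_n$ to an exact solution by solving backward in time, and then
read off the singularity.

\begin{proof}[Existence]
Let $z^n$ be the solution of $\cP(z^n)=0$ with $z^n(t_{n+1})=W_n(t_{n+1})$. We show
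by induction on $n\geqslant0$ that $z^n$ exists on $[t_0,t_{n+1}]$, and that for all
$s$
\begin{alignat}{2}
\lVert z^n-W_n\rVert_{H^s}&\leqslant k_{n+1}^{C_s}e^{-\sqrt\ell L_{n+1}/4}
&\quad&\text{on }[t_n,t_{n+1}],
\label{equation:last}\\
\lVert z^n-z^{n-1}\rVert_{H^s}&\leqslant k_{n+1}^{C_s}e^{-cL_n/8}
&&\text{on }[t_0,t_n],\ \text{if }n\geqslant1.
\label{equation:cauchy}
\end{alignat}
Here $c$ is the constant in (W4), and $C_s$ does not depend on $n$.

Estimate \eqref{equation:last} follows from (W1), (W2) and
Lemma~\ref{theorem:stability}, with $m_0=k_{n+1}^C$, $Q=Ce^{-\gamma K}L_{n+1}$ and
$Q'=\sqrt\ell L_{n+1}$. The smallness of $|\jn W_n|_W$ follows by summing (W3).

Let $n\geqslant1$. By the inductive hypothesis, $z^{n-1}-W_i=o(1)$ in $H^8$ on
$[t_i,t_{i+1}]$ for every $i<n$. Since $z^{n-1}$ is an exact solution, it follows that
$r_{z^{n-1}}\leqslant Cr_{W_i}$ there. By (W2),
$$
\int_{t_0}^{t_n}r_{z^{n-1}}dt\leqslant Q:=Ce^{-\gamma K}L_n.
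$$
Estimate \eqref{equation:tame}, applied from the time $t_n$, gives
$\lVert z^{n-1}\rVert_{H^s}\leqslant k_{n+1}^{C_s}e^{C_1Q}$ on $[t_0,t_n]$. By
\eqref{equation:last}, (W1), (W2) and (W4),
$$
\lVert z^n(t_n)\rVert_{H^s}\leqslant k_{n+1}^{C_s},\qquad
\lVert z^n(t_n)-z^{n-1}(t_n)\rVert_{L^2}\leqslant e^{-cL_n/2}.
$$
The exponents $C_s$ in these bounds come only from (W2), \eqref{equation:tame} and
\eqref{equation:last}, so they do not grow with $n$. The constants $C$, $c$ and $C_2$
do not depend on $K$. \emph{We fix $K$ so large that
$C_2Ce^{-\gamma K}\leqslant c/2$.} Lemma~\ref{theorem:stability}, with $W=z^{n-1}$ and
$Q'=cL_n/2$, now gives \eqref{equation:cauchy}.

We have $\log k_{n+1}\leqslant2^n\sqrt\ell$ and $L_n=\ell^{\,n+10}$. So, for each $s$,
the right hand sides of \eqref{equation:last} and \eqref{equation:cauchy} are summable
in $n$, and their sums tend to zero as $k_1\to\infty$. Since $t_n\uparrow0$, the $z^n$
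converge to a smooth solution $z$ of $\cP(z)=0$ on $[t_0,0)\times\TT$. Moreover,
\begin{equation}
\sup_{n\geqslant0}\ \sup_{t_n\leqslant t\leqslant t_{n+1}}
\lVert z(t)-W_n(t)\rVert_{H^s}=o(1)\quad\text{for each }s.
\label{equation:close}
\end{equation}
Put $T=\ell$ and $u(t)=(e^{-i\omega t}z_1,z_2)(t-T)$. Then $u$ solves
\eqref{equation:pde} on $[0,T)$.
\end{proof}

\begin{proof}[Smallness and blow-up]
By \eqref{equation:close} and Proposition~\ref{theorem:layers}, $u(0)\to Ze_1$ in
$C^\infty$ as $k_1\to\infty$. Summing (W3) with $s=1$ gives
$\sup_t|\jn(z-Ze_1)|_W=o(1)$. Since $Z=O(\ep)$ in every $C^s$, we obtain (i) and the
first part of (ii) by taking $\ep$ small and then $k_1$ large.

Now fix $k_1$. As $n\to\infty$, we have $\log V_n=O(n^2)$, while $\log k_n$ grows like
$2^n$. So the bounds in (W3) are summable for every $s<2$. Hence $|\jn^sz(t)|_W$ is
bounded on $[t_0,0)$, which gives the second part of (ii).

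Finally, let $t_n\leqslant t\leqslant t_{n+1}$ with $n\geqslant1$. Then
$|t|\geqslant K/V_n$. By (W4) and \eqref{equation:close},
$$
\lVert z(t)\rVert_{H^2}\geqslant V_n\geqslant|t|^{-1}.
$$
This proves (iii).
\end{proof}

\end{document}
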